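\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{The}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title{The Stochastic Sandpile on $\Z$ Stays Active at its Critical Density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the stochastic sandpile on $\Z$, a site holding at least two particles sends two of them to independently chosen neighbors. Started from i.i.d.\ Poisson numbers of particles with mean $\rho$, the system is known to fixate for $\rho<\rho_c$ and to stay active for $\rho>\rho_c$.

We prove that it stays active at $\rho=\rho_c$. The same holds for a class of other initial laws with mean $\rho_c$, including the geometric law, although it does not hold for all of them. The proof treats the sandpile as a system with site-based feedback and explores it from left to right with a right jumps Markov chain.
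\end{abstract}

\section{Introduction and Statement of Results}

This paper concerns the critical point of the stochastic sandpile, the abelian version of Manna's model \cite{Manna}. Informally, each site of $\Z$ holds a finite number of particles, and is \emph{unstable} if it holds two or more. An unstable site \emph{topples} at rate one: two of its particles leave, and each moves independently to a uniformly chosen neighbor. The system \emph{fixates} if every site topples finitely often, and \emph{stays active} otherwise.

We will work with the following construction, which does not involve the clocks.
\begin{itemize}
\item The \emph{initial configuration} $(\eta(x))_{x\in\Z}$ is i.i.d.\ with law $\mu$ and finite mean $\rho$.
\item Each site $x$ has a \emph{stack} of instructions, each of which is ``left'' or ``right'' with probability $1/2$, independently of everything else. A toppling uses the next two instructions. $L_x(k)$ and $R_x(k)$ are the numbers of left and right instructions among the first $k$.
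\item $u_n(x)$ is the number of instructions used at $x$ when unstable sites of $[-n,n]$ are toppled until none remain. It does not depend on the order of the topplings. The \emph{odometer} is the increasing limit $u=\lim_n u_n$.
\end{itemize}

Rolla and Sidoravicius \cite{RS} showed that the probability of fixation equals $\P(u(0)<\infty)$ and is $0$ or $1$. They also showed that there is a $\rho_c\in[1/4,1]$ such that, for $\mu=\mathrm{Poisson}(\rho)$, the system fixates if $\rho<\rho_c$ and stays active if $\rho>\rho_c$. Podder and Rolla \cite{PR} improved the lower bound to $1/2$. Hoffman, Hu, Richey and Rizzolo \cite{HHRR} proved that $\rho_c<1$, and Campailla, Forien and Taggi \cite{CFT} extended this to all dimensions. To our knowledge, the behavior at $\rho=\rho_c$ has remained undecided.

For the related activated random walk, activity at the critical density was conjectured in \cite{DRS}. Cabezas, Rolla and Sidoravicius \cite{CRS} proved it for totally asymmetric jumps on $\Z$ and for infinite sleep rate. The symmetric one-dimensional model was analyzed in depth in \cite{HJJ,Forien}, and its supercritical phase with sleeping initial particles in \cite{Expl}. The sandpile has a difficulty that activated random walk with active initial particles does not have. A site remembers the parity of the number of particles it has emitted, and at time zero all these parities have the value that lets a particle rest.

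Our main theorem decides the critical case.

\begin{The}\label{thm:main}
If $\mu=\mathrm{Poisson}(\rho_c)$, then the stochastic sandpile on $\Z$ a.s.\ stays active. Thus, with Poisson initial data, the sandpile fixates if and only if $\rho<\rho_c$.
\end{The}

Since $\P(u_n(0)>M)$ is continuous in $\rho$ for fixed $n$ and $M$, we obtain the following.

\begin{Cor}
With Poisson initial data, $u(0)\to\infty$ in probability as $\rho\uparrow\rho_c$.
\end{Cor}

The next theorem treats other initial laws. Write $\beta$ for the Bernoulli$(1/4)$ law.

\begin{The}\label{thm:other}
Suppose that $\mu$ has mean $\rho_c$ and finite variance, and that $\mu=\nu*\beta$ for a probability measure $\nu$ on $\{0,1,\dots\}$. Then the sandpile a.s.\ stays active.
\end{The}

\noindent{\bf Remark 1.} The only candidate for $\nu$ is $\nu(k)=\frac43\sum_{j\le k}(-\frac13)^{k-j}\mu(j)$. It is nonnegative if $\mu(k+1)\ge\mu(k)/3$ for all $k$, so the geometric law with mean $\rho_c$ is covered. The Poisson law is not, because its generating function does not vanish at $-3$.

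\medskip
\noindent{\bf Remark 2.} Some condition beyond the mean and variance is needed. A Bernoulli$(\rho_c)$ configuration has no unstable site.

\medskip
Our starting point is the method of Pinsky and Travers \cite{PT} for random walk with site-based feedback. They generate the jumps from each site by a finite Markov chain, cut the jump sequence into sessions at the left jumps, and follow the number of right jumps from site to site. The resulting right jumps chain, which has antecedents in \cite{KKS,KOS}, is then studied by criteria of Lamperti type. For the sandpile, the state of the single site chain is the parity.

Two further ingredients come from earlier work. Hoffman, Johnson and Junge \cite{HJJ} read the odometers of activated random walk as paths, extended the stacks downward, and concatenated optimal blocks. Section~\ref{sec:fix} adapts their construction. Uniformly random parities appear in the exact sampling theorem of Campailla and Forien \cite{CF}.

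The new part of the proof shows that fixation at density $\rho$ implies fixation at a larger density. We hide the true sandpile, with its special initial parities, inside stacks whose parities are stationary. The randomness of $\eta$ conceals the places where the true stacks begin. That it does so well enough follows from a second moment bound like the one for directed polymers in weak disorder \cite{Bolt}, which here expresses the transience of the difference of two right jumps chains. We then exploit density fluctuations of order $n^{-1/2}$ on $n$ sites, in the spirit of \cite{CCFS}, in nearly independent trials on many scales.

Our results leave an \emph{open problem}: decide whether every i.i.d.\ law with mean $\rho_c$ and $\P(\eta(0)\ge2)>0$ stays active. Our method does not cover laws close to a Bernoulli law.

Section~\ref{sec:prelim} introduces the auxiliary chains and some basic lemmas. Section~\ref{sec:fix} gives a sufficient condition for fixation, and Section~\ref{sec:hide} describes the hiding construction. The theorems are proved in Section~\ref{sec:crit}. Two computations are deferred to the appendices.

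\section{Preliminaries}\label{sec:prelim}

\subsection{Auxiliary Markov Chains}

\subsubsection{The Single Site Chain}

Draw a stack as the up-right lattice path through the points $(L(k),R(k))$, $k\ge0$, and \emph{mark} the points with $k$ even. Let $U(\ell)$ be the number of right instructions before the $\ell$-th left instruction, with $U(0)=0$. \emph{Session} $\ell$ consists of the points $(\ell,r)$ with $U(\ell)\le r\le U(\ell+1)$. The lengths $\Gamma(\ell)=U(\ell+1)-U(\ell)$ are i.i.d.\ with $\P(\Gamma=k)=2^{-k-1}$, $k\ge0$. The \emph{phase} $\omega(\ell)$ is $0$ if the first point of session $\ell$ is marked, and $1$ otherwise. It is a Markov chain:
\begin{equation}\label{eq:phase}
\omega(\ell+1)=\omega(\ell)+\Gamma(\ell)+1 \pmod 2,\qquad \E(-1)^{\Gamma+1}=-\tfrac13 .
\end{equation}

A \emph{column} is a doubly infinite up-right path in $\Z^2$ with every second point marked. We use the same notation for columns, now with $\ell\in\Z$. The \emph{shape} $(\Gamma(\ell),\omega(\ell))_{\ell\in\Z}$ is called \emph{stationary} if the $\Gamma(\ell)$ are i.i.d.\ as above and $\omega(0)$ is an independent fair bit. This law is invariant under shifts of $\ell$. A \emph{free column} has a stationary shape and $U(0)=0$. The following property is immediate.
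\begin{itemize}
\item[(F)] In a free column, fix $\ell$ and take the first marked point at or after the first point of session $\ell$. Its displacement from that first point is $(0,0)$, $(0,1)$ or $(1,0)$, with probabilities $\frac12,\frac14,\frac14$. The steps that follow it are i.i.d.\ fair and independent of the displacement.
\end{itemize}

\subsubsection{The Right Jumps Chain}

Given independent stacks or columns and integers $g(x)$, the \emph{right jumps chain with migration} $g$ is
\begin{equation}\label{eq:chain}
Z_{x+1}=U_x(Z_x)+g(x).
\end{equation}
For stacks we set $U_x(\ell)=0$ when $\ell<0$. Since $U_x$ is nondecreasing, the chain is monotone in $Z_1$ and in $g$.

\begin{Lem}\label{lem:chain}
\begin{itemize}
\item[(i)] If $g\equiv h$ and $Z_1=h\ge1$, then $\P(hx/2\le Z_x\le 2hx)\ge1-2e^{-ch}$ for all $x\ge1$, where $c>0$ is an absolute constant.
\item[(ii)] If $g\equiv2$ and $Z_1=z\ge2$, then $\P(\min_xZ_x<K)\le K/(z-1)$.
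\end{itemize}
\end{Lem}

\begin{proof}
For $\ell\ge0$ we have $\E s^{U(\ell)}=(2-s)^{-\ell}$. In case (i), induction gives $\E s^{Z_x}=\big(s/(x-(x-1)s)\big)^h$. So $Z_x$ is a sum of $h$ independent geometric variables with mean $x$, and Chernoff's bound applies uniformly in $x$. In case (ii), for $\ell\ge2$,
\[
\E\frac1{U(\ell)+1}=\int_0^1(2-s)^{-\ell}\,ds\le\frac1{\ell-1}.
\]
Hence $1/(Z_x-1)$ is a supermartingale, and the maximal inequality gives the claim.
\end{proof}

\subsection{Paths and Scores}

Let $C_1,C_2,\dots$ be i.i.d.\ free columns. A \emph{path} of length $n$ is a sequence of marked points $(\ell_x,r_x)\in C_x$, $1\le x\le n$, whose \emph{slopes} $v_x=\ell_{x+1}-r_x$, with $r_0=0$, satisfy
\[
v_0\le0,\qquad v_x\le v_{x-1}+1\quad(1\le x<n).
\]
Its \emph{score} is $v_{n-1}+1$, and $X_n$ is the largest score of a path of length $n$. One should think of $-v_x$ as the net flow from $x$ to $x+1$, and of $X_n$ as the number of particles that $n$ sites can retain.

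Any two consecutive sessions contain a marked point, so there is a path with $v_0\ge-1$ and nondecreasing slopes. Thus $0\le X_n\le n$. Moreover $X_1=1$ exactly when session $0$ of $C_1$ contains a marked point, so $\E X_1=3/4$.

\subsection{Basic Lemmas}

The first lemma is a form of the least action principle of \cite{RS}.

\begin{Lem}\label{lem:lap}
Suppose that $w:\Z\to\{0,1,\dots\}$ satisfies, for every $x$,
\begin{equation}\label{eq:stable}
\eta(x)+R_{x-1}(w(x-1))+L_{x+1}(w(x+1))-w(x)\le \mathbf 1\{w(x)\text{ is even}\}.
\end{equation}
Then $u\le w$.
\end{Lem}

\begin{proof}
Consider the first toppling that takes the number of used instructions above $w$, say at $x$. Just before it, $x$ holds at least two particles and has used an even number $k\in\{w(x)-1,w(x)\}$ of instructions. The left side of \eqref{eq:stable} is then at least $2-(w(x)-k)$, which exceeds the right side.
\end{proof}

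The second lemma allows paths to be restarted. Let $(\mathcal F_x)$ be a filtration. Let $(C_x)$ be adapted columns and $(m_x)$ adapted integers, and suppose that the shape of $C_{x+1}$ is stationary and independent of $\mathcal F_x$. An \emph{$m$-path from $(r,v)$ at $T$} is a sequence of marked points $(\ell_x,r_x)\in C_x$, $x>T$, whose slopes, computed with $r_T=r$, satisfy $v_T\le v$ and $v_x\le v_{x-1}+1-m_x$.

\begin{Lem}\label{lem:restart}
Let $T$ be a finite stopping time and let $(r,v)$ be $\mathcal F_T$-measurable. There are i.i.d.\ free columns $(C'_j)_{j\ge1}$, independent of $\mathcal F_T$ and adapted to $(\mathcal F_{T+j})$, whose paths are in bijection with the $m$-paths from $(r,v)$ at $T$. The slopes are related by
\[
v_{T+j}=v'_j+v-(m_{T+1}+\dots+m_{T+j}).
\]
\end{Lem}

\begin{proof}
Put $v^0_x=v-\sum_{T<y\le x}m_y$ and $r^0_T=r$. Define recursively $\ell^0_{x+1}=r^0_x+v^0_x$ and $r^0_{x+1}=U_{x+1}(\ell^0_{x+1})$. Let $C'_{x-T}$ be $C_x$ translated by $-(\ell^0_x,r^0_x)$. It is determined by the shape of $C_x$ shifted by the predictable amount $\ell^0_x$, so it is free and independent of the past. The translations subtract $v^0_x$ from the slopes.
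\end{proof}

\section{A Sufficient Condition for Fixation}\label{sec:fix}

\begin{Prop}\label{prop:fix}
Let $\tau\ge1$ be a stopping time for the free columns with $\E\tau<\infty$. If $\rho<\E X_\tau/\E\tau$, then the sandpile with $\mathrm{Poisson}(\rho)$ initial data fixates.
\end{Prop}

Taking $\tau=1$ gives the a priori bound $\rho_c\ge3/4$, which we use below.

\begin{proof}
Choose $K\ge1$ with $\rho+3^{-K}<\E X_\tau/\E\tau$.

\medskip\noindent\emph{Step 1}: Replacing stacks by columns.\\
By \eqref{eq:phase}, the phase $\omega_x(K)$ of the stack at $x$ can be coupled with a fair bit $\omega'_x$ so that $B_x=\mathbf 1\{\omega_x(K)\ne\omega'_x\}$ has mean at most $3^{-K}$. We do this independently of $(\Gamma_x(\ell))_{\ell\ge K}$, and independently over $x$. Let $C_x$ be the column that has the same points as the stack in sessions $\ell\ge K$, has fresh i.i.d.\ session lengths for $\ell<K$, and has phase $\omega'_x$ at $K$. Its shape is stationary. If $B_x=0$, its marks in sessions $\ell\ge K$ are those of the stack. Put $m_x=\eta(x)+B_x$.

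\medskip\noindent\emph{Step 2}: An infinite $m$-path.\\
Fix a large integer $N$, and start at $T=0$ from $(R_0(N),-\eta(0))$. Apply Lemma~\ref{lem:restart} and follow a path of length $\tau$ and score $X_\tau$ in the resulting free columns. Restart from its last point with the largest permitted slope, and repeat. This gives an infinite $m$-path made of blocks whose lengths and scores $(\tau_j,X^j)$ are i.i.d.\ copies of $(\tau,X_\tau)$.

In a path of length $\tau_j$ with nonnegative score, all slopes are at least $-\tau_j$. So, if $\tau_1+\dots+\tau_j\le x<\tau_1+\dots+\tau_{j+1}$, then
\[
v_x\ge-\eta(0)+(X^1+\dots+X^j)-\tau_{j+1}-(m_1+\dots+m_x).
\]
The right side tends to $+\infty$ a.s., by the strong law. The laws of the sequences $(\tau_j,X^j)$ and $(m_x)$ do not depend on $N$. Hence there are $C$ and $x_0\ge1$, not depending on $N$, such that with probability at least $0.9$ we have $v_x\ge g(x)$ for all $x\ge 0$. Here $g(x)=-C$ for $x<x_0$, and $g(x)=2$ for $x\ge x_0$.

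\medskip\noindent\emph{Step 3}: The path stays in the stacks.\\
Run the chain \eqref{eq:chain} on the stacks with this $g$, from $Z_1=R_0(N)-C$. As $N\to\infty$, the values $Z_1,\dots,Z_{x_0}$ tend to infinity in probability. By Lemma~\ref{lem:chain}(ii), for large $N$ we have $\min_xZ_x\ge K$ with probability at least $0.9$. On these two events, induction gives $\ell_x\ge Z_x\ge K$ for all $x$, because $\ell_{x+1}=r_x+v_x\ge U_x(\ell_x)+g(x)$.

Set $w(0)=N$ and $w(x)=\ell_x+r_x$ for $x\ge1$. At $x\ge1$, the left side of \eqref{eq:stable} is $\eta(x)+v_x-v_{x-1}\le1-B_x$, and $w(x)$ is even if $B_x=0$. So \eqref{eq:stable} holds for all $x\ge1$. Also $L_1(w(1))\le R_0(N)-\eta(0)$.

The mirror image of this construction defines $w$ on the negative integers, with $R_{-1}(w(-1))\le L_0(N)-\eta(0)$. Adding the last two inequalities gives \eqref{eq:stable} at $0$. Both constructions succeed with probability at least $0.6$. Lemma~\ref{lem:lap} and the zero-one law complete the proof.
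\end{proof}

\section{Hiding the Sandpile in Free Columns}\label{sec:hide}

Suppose that a law $\mu$ is written as
\begin{equation}\label{eq:decomp}
\mu=\nu*\beta+\eps\delta_6,
\end{equation}
where $\nu$ is a nonnegative measure on $\{0,1,\dots\}$ of mass $1-\eps$. The laws in Theorem~\ref{thm:other} have this form with $\eps=0$. The following lemma is proved in Appendix~\ref{app:poisson}.

\begin{Lem}\label{lem:poisson}
For $\rho\in[3/4,2]$, the law $\mathrm{Poisson}(\rho)$ has the form \eqref{eq:decomp} with $\eps=e^{-4\rho}/729<7\cdot10^{-5}$.
\end{Lem}

Fix $n$ and an integer $\hat v_{-1}$, and put $\hat r_0=0$. Let $K_1,\dots,K_{n+1}$ be i.i.d.\ and independent of the free columns, with $\P(K_x=k)=\nu(k)$ and $\P(K_x=*)=\eps$. We define the \emph{floor} $(\hat\ell_x,\hat r_x)\in C_x$ and weights $W_x$ recursively for $1\le x\le n+1$. Write $\lambda=\hat r_{x-1}+\hat v_{x-2}$.
\begin{itemize}
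\item If $K_x=k$ (a \emph{regular} step), the floor point is the first marked point at or after the first point of session $\lambda+k$, and $W_x=1$.
\item If $K_x=*$ (an \emph{exceptional} step), the floor point is the first point of session $\lambda+6$. We set $W_x=2$ if it is marked, and $W_x=0$ otherwise.
\item In both cases $\hat v_{x-1}=\hat\ell_x-\hat r_{x-1}$ and $\hat\eta(x-1)=\hat v_{x-1}-\hat v_{x-2}$.
\end{itemize}
Each weight has conditional mean one given the past. So $d\Q=W\,d\P$, with $W=\prod_xW_x$, is a probability measure. We call the sequence of steps of $C_x$ after its floor point the \emph{hidden stack} at $x$.

\begin{Lem}\label{lem:hidden}
Under $\Q$, all floor points are marked, $\hat\eta(0),\dots,\hat\eta(n)$ are i.i.d.\ with law $\mu$, and the hidden stacks consist of i.i.d.\ fair instructions independent of $\hat\eta$.
\end{Lem}

\begin{proof}
Condition on the first $x-1$ columns and on $K_1,\dots,K_{x-1}$. By (F), a regular step contributes $\nu*\beta$ to the law of $\hat\eta(x-1)$. An exceptional step, after weighting, contributes $\eps\delta_6$. In both cases the floor point is marked and is followed by independent fair steps.
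\end{proof}

The next proposition says that $\Q$ cannot be told apart from $\P$ by looking at the columns, however large $n$ is. Its proof is in Appendix~\ref{app:moment}.

\begin{Prop}\label{prop:moment}
Let $\mu=\mathrm{Poisson}(\rho)$ with $\rho\in[3/4,2]$, decomposed as in Lemma~\ref{lem:poisson}, and let $\overline W=\E(W\mid C_1,C_2,\dots)$. Then $\E\overline W^2\le2$ for all $n$.
\end{Prop}

By the Cauchy--Schwarz inequality, every event $E$ determined by the columns then satisfies
\begin{equation}\label{eq:CS}
\P(E)\ge\Q(E)^2/2 .
\end{equation}
If $\eps=0$, then $W=1$ and \eqref{eq:CS} is trivial.

\section{The Critical Case}\label{sec:crit}

\begin{Prop}\label{prop:tau}
Let $\mu$ be the law in Theorem~\ref{thm:main} or a law as in Theorem~\ref{thm:other}, and write $\rho=\rho_c$. If the sandpile with initial law $\mu$ fixates, then $\tau=\inf\{n: X_n\ge\rho n+1\}$ has finite mean.
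\end{Prop}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:other}]
Suppose the sandpile fixates. Then Proposition~\ref{prop:tau} gives $\E X_\tau/\E\tau\ge\rho_c+1/\E\tau>\rho_c$. By Proposition~\ref{prop:fix}, the Poisson sandpile fixates at some density above $\rho_c$. This contradicts the definition of $\rho_c$.
\end{proof}

To prove Proposition~\ref{prop:tau}, we look for a path of high score in each of a sequence of disjoint strips of the columns.

\subsection{The Strips}

Let $\Lambda$ be a large constant, chosen in Step 1 below. For large $i$ put
\[
D_i=(21/20)^i,\qquad d_i=D_i/200,\qquad n_i=\lceil D_i^2/\Lambda^2\rceil,\qquad \rho_i=\rho+2\Lambda^2/D_i,
\]
\[
b_i(x)=\rho_ix-D_i,\qquad g_i^-(x)=\lfloor b_i(x)-d_i\rfloor,\qquad g_i^+(x)=\lfloor b_i(x)+3d_i\rfloor .
\]
Since $b_i(x)-b_{i+1}(x)\ge D_i/20=10d_i$ for $x\ge0$, we have
\begin{equation}\label{eq:buffer}
g_i^-(x)-g_{i+1}^+(x)\ge d_i .
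\end{equation}
The \emph{fence} $Z^{i,\pm}$ is the chain \eqref{eq:chain} on the free columns with migration $g_i^\pm$, started from $Z_1^{i,\pm}=g_i^\pm(0)$. By monotonicity, $Z^{i+1,+}_x\le Z_x^{i,-}\le Z_x^{i,+}$. \emph{Strip} $i$ consists of the sessions $\ell$ of $C_x$ with $Z_x^{i,-}\le\ell<Z_x^{i,+}$, for $x\ge1$.

Let $E_i$ be the event that, for some $m\le n_i$, there is a path of length $m$ inside strip $i$ with score at least $\rho m+1$. On $E_i$ we have $\tau\le n_i$.

\subsection{A Single Strip}

\begin{Lem}\label{lem:one}
Under the hypotheses of Proposition~\ref{prop:tau}, $\P(E_i)\ge1/8$ for all large $i$.
\end{Lem}

\begin{proof}
We drop the index $i$ from $D,d,n,b,g^\pm,Z^\pm$. First we choose a law $\mu_i$ with mean $\rho_i$.

In the Poisson case let $\mu_i=\mathrm{Poisson}(\rho_i)$, and note that $\rho_i\in[3/4,2]$. In the other case $\nu$ is not a point mass, since its mean lies in $[1/2,3/4]$. Take a bounded $f$ with $\sum_k f(k)\nu(k)=0$ and $\sum_k kf(k)\nu(k)=1$, and let $\mu_i=\big((1+(\rho_i-\rho)f)\nu\big)*\beta$.

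In both cases the variances of the $\mu_i$ are bounded, and
\begin{equation}\label{eq:chi}
\sum_k\frac{\mu_i(k)^2}{\mu(k)}\le1+C(\rho_i-\rho)^2,\qquad n(\rho_i-\rho)^2\to4\Lambda^2 .
\end{equation}
Construct the floor and $\Q$ from $\mu_i$, with $\hat v_{-1}=-\lfloor D\rfloor$. By \eqref{eq:CS}, it suffices to prove that $\Q(E_i)\ge1/2$. Below, ``with high probability'' means with $\Q$-probability tending to one as $i\to\infty$.

\medskip\noindent\emph{Step 1}: The floor lies well inside the strip.\\
By Lemma~\ref{lem:hidden}, $\hat v$ is a random walk whose mean is within $3$ of $b(x)$. Since $d/\sqrt n\to\Lambda/200$, Kolmogorov's inequality allows us to fix $\Lambda$ so that, for large $i$, the event
\[
G=\{|\hat v_x-b(x)|\le d\text{ for }0\le x\le n\}
\]
has $\Q(G)\ge3/4$. On $G$ we have $\hat\ell_{x+1}=\hat r_x+\hat v_x\ge U_x(\hat\ell_x)+g^-(x)$, and so $\hat\ell_x\ge Z^-_x$ by induction.

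Let $h=\lceil d\rceil$ and $\Delta_x=Z_x^+-\hat\ell_x$. Let $\hat U_x$ be the function $U$ of the hidden stack at $x$. On $G$ we have $\Delta_1\ge h$, and inductively
\[
\Delta_{x+1}=\hat U_x(\Delta_x)+g^+(x)-\hat v_x\ge\hat U_x(\Delta_x)+h .
\]
Now apply Lemma~\ref{lem:chain}(i) to the hidden stacks, and recall that $n=O(h^2)$. With high probability, either $G$ fails or
\begin{equation}\label{eq:room}
Z_x^-\le\hat\ell_x\quad\text{and}\quad\hat\ell_x+hx/2\le Z_x^+,\qquad 1\le x\le n .
\end{equation}

\medskip\noindent\emph{Step 2}: The hidden odometer.\\
Form a sandpile on $\Z$ that uses $\hat\eta$ and the hidden stacks on $[1,n]$, and uses independent $\mu$-distributed particle numbers and fresh stacks elsewhere. By Lemma~\ref{lem:hidden} and \eqref{eq:chi}, its law has a density with respect to the law of the $\mu$-sandpile, and this density is bounded in $L^2$ uniformly in $i$. So events whose probability tends to one for the $\mu$-sandpile hold with high probability.

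Let $L_x$ and $R_x$ denote the total numbers of left and right jumps from $x$. For the $\mu$-sandpile they are finite by hypothesis, and they form a stationary ergodic sequence. Choose $C_0$ with $\P(L_0\le C_0)>0$, and let $a(x)$ be the last site $a\le x$ with $L_a\le C_0$. Then $x-a(x)=o(x)$ a.s., by the ergodic theorem.

Put $H=\lceil2D\rceil+1$. The following statements therefore hold with high probability.
\begin{itemize}
\item[(a)] $L_1<h/2$ and $|L_{n+1}-R_n|\le D/2$.
\item[(b)] For every $x\ge1$, either $L_x<h/2$, or $a(x)\ge1$ and $x-a(x)+1\le x/3000$.
\item[(c)] For all $1\le a\le x\le n$, the chain \eqref{eq:chain} on the hidden stacks with migration $H$, started from $H$ at site $a$, is at most $2H(x-a+1)$ at site $x$.
\end{itemize}
For (b), the second alternative holds for all but finitely many $x$, and $h\to\infty$. For (c), use Lemma~\ref{lem:chain}(i) and a union bound.

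Let $m$ be the first $y\in[1,n]$ with $L_{y+1}-R_y>2D$, or $m=n$ if there is none. For $1\le y<m$ we have $R_y\le\hat U_y(L_y+1)$, and hence
\[
L_{y+1}+1\le\hat U_y(L_y+1)+H .
\]
Suppose $x\le m$ and the second alternative in (b) holds. Since $L_{a(x)}+1\le H$ for large $i$, comparison with the chain in (c) started at $a(x)$ gives $L_x\le2Hx/3000<hx/2$. In either case,
\begin{equation}\label{eq:thin}
L_x<hx/2,\qquad1\le x\le m .
\end{equation}

\medskip\noindent\emph{Step 3}: The path.\\
Assume that $G$, \eqref{eq:room} and (a)--(c) hold. Consider the points
\[
(\ell_x,r_x)=(\hat\ell_x+L_x,\ \hat r_x+R_x)\in C_x,\qquad1\le x\le m .
\]
They are marked, because the floor points are marked and $L_x+R_x$ is even. They lie in strip $i$ by \eqref{eq:room} and \eqref{eq:thin}.

Their slopes are $v_0=\hat v_0+L_1\le-D+d+h/2\le0$ and $v_x=\hat v_x+L_{x+1}-R_x$ for $1\le x<m$. We use the last formula to define $v_m$ as well. For $2\le x\le m$,
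\[
v_x-v_{x-1}=\hat\eta(x)+R_{x-1}+L_{x+1}-L_x-R_x ,
\]
which is the final number of particles at $x$, and so is at most $1$. For $x=1$ the same holds with the nonnegative term $R_0$ omitted. So the points form a path, and its score is at least $v_m$.

If $L_{m+1}-R_m>2D$, then $v_m\ge b(m)-d+2D\ge\rho m+D-d$. Otherwise $m=n$, and since $(\rho_i-\rho)n\ge2D$, statement (a) gives $v_n\ge\rho n+D/2-d$. In both cases $E_i$ occurs. Hence $\Q(E_i)\ge3/4-o(1)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tau}}

Fix a large $i_0$ and $k\ge i_0$, and consider the ordered fences
\[
Z^{k+1,+}\le Z^{k,-}\le Z^{k,+}\le\dots\le Z^{i_0,-}\le Z^{i_0,+}.
\]
The \emph{contents} of the layer between two consecutive fences are its session lengths, listed in each column upward from the lower fence. The width of a layer in column $x+1$ is the sum of its session lengths in column $x$, plus the difference of the two migrations. So each layer determines its own widths.

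Given the earlier columns, different layers occupy disjoint known ranges of sessions in the next column. By induction on the column, the contents of the layers are independent of one another and of the phases along $Z^{k+1,+}$.

The event $E_i$ is a function of the contents of strip $i$ and of the phases $\omega_x(Z_x^{i,-})$, $x\le n_i$. These phases are i.i.d.\ fair bits, independent of the contents of strip $i$.

Let $\mathcal G_i$ be generated by the phases along $Z^{k+1,+}$ and the contents of all layers below $Z^{i+1,+}$. It determines $E_{i+1},\dots,E_k$ and the phases along $Z^{i+1,+}$. The phases along $Z^{i,-}$ are obtained from the latter by applying \eqref{eq:phase} across the layer between these two fences. By \eqref{eq:buffer}, that layer has width at least $d_i$ in every column. So, given $\mathcal G_i$ and the earlier columns of that layer, each new phase is within $3^{-d_i}$ of a fair bit in total variation. The contents of strip $i$ are independent of all this. By Lemma~\ref{lem:one}, if $i_0$ is large enough then
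\[
\P(E_i\mid\mathcal G_i)\ge\P(E_i)-n_i3^{-d_i}\ge\tfrac1{10},\qquad i_0\le i\le k .
\]
Therefore $\P(\tau>n_k)\le(9/10)^{k-i_0+1}$. Since $n_k=O((21/20)^{2k})$ and $(21/20)^2\cdot\frac9{10}<1$,
\[
\E\tau\le n_{i_0}+\sum_{k\ge i_0}n_{k+1}\P(\tau>n_k)<\infty .
\]
\hfill$\square$

\appendix

\section{Proof of Lemma \ref{lem:poisson}}\label{app:poisson}

Define $\nu$ by
\begin{equation}\label{eq:nu}
\sum_k\nu(k)\zeta^k=\frac{4\,(e^{\rho(\zeta-1)}-\eps\zeta^6)}{3+\zeta}.
\end{equation}
The numerator vanishes at $\zeta=-3$, so the right side is entire. Its value at $1$ is $1-\eps$. It remains to check that $\nu\ge0$.

For $k\ge6$, we have $\nu(k)=4\sum_{j>k}(-3)^{j-k-1}e^{-\rho}\rho^j/j!$. The terms alternate in sign, and they decrease in absolute value since $3\rho<8$. So $\nu(k)\ge0$.

For $k\le5$, we have $\nu(k)=\frac43e^{-\rho}(-\frac13)^kT_k(-3\rho)$, where $T_k(y)=\sum_{j\le k}y^j/j!$. For even $k$, the polynomial $T_k$ is positive on the real line. For odd $k$ it is therefore increasing. The values of $T_1,T_3,T_5$ at $-9/4$ are $-1.25$, $-0.617\ldots$ and $-0.029\ldots$, so $T_k(-3\rho)<0$ for $\rho\ge3/4$. \hfill$\square$

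\section{Proof of Proposition \ref{prop:moment}}\label{app:moment}

Run two floors in the same columns, with independent variables $K_x$ and $K'_x$. Then $\E\overline W^2=\E WW'$. By stationarity of the shapes, $\E WW'=\mathcal T^{n+1}1(0,0)$. Here $\mathcal T$ is the transition operator, weighted by $W_xW'_x$, of the differences
\[
(\Delta r,\Delta v)=(\hat r_x-\hat r'_x,\ \hat v_{x-1}-\hat v'_{x-1}).
\]
We bound the powers of $\mathcal T$ by letting them act on the characters $e_{t,s}=e^{i(t\Delta r+s\Delta v)}$.

Throughout, $z=e^{it}$, $\zeta=e^{is}$ and $c_\theta=1-\cos\theta$. We write $u=s-t$ and
\[
a=\frac1{2-z},\qquad b=-\frac1{2+z}.
\]
Integrals are over $T\in(-\pi,\pi]$ with respect to $dT/2\pi$. Let $a^{(y)}=a^y$ for $y\ge0$ and $a^{(y)}=\bar a^{|y|}$ for $y<0$. For $z\ne\pm1$ we have $a^{(y)}=\int e^{iTy}P_a$, where $P_a$ is the Poisson kernel of the unit disc at $a$, and similarly for $b$. Since $|2\mp z|^2=1+2|1\mp z|^2$,
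\begin{equation}\label{eq:half}
\Big|(1-z)\sum_{y\ge1}a^ye^{-iTy}\Big|=\sqrt{P_a/2},\qquad
\Big|(1+z)\sum_{y\ge1}b^ye^{-iTy}\Big|=\sqrt{P_b/2}.
\end{equation}

\subsection{The Kernel}

Fix $K_x$ and $K_x'$, and let $k,k'$ be their values, with $*$ read as $6$. The two target sessions differ by $y=\Delta r+\Delta v+k-k'$. Let $B,B'\in\{0,1\}$ indicate that the floor points lie one session above their targets. The new value of $\Delta v$ is $\Delta v+k-k'+B-B'$. Define
\[
g(y)=\E\big[W_xW_x'\,z^{\hat r_x-\hat r'_x}\zeta^{B-B'}\big],
\]
with subscripts $r$ and $e$ recording whether the unprimed and primed steps are regular or exceptional.

Let $y\ge1$. After weighting, the primed floor point is marked and is followed by fair steps. From it, the unprimed target is reached after $j=y-B'$ left steps and some number $J$ of right steps. The phase there is $j+J$ modulo $2$, and
\[
\E z^J=a^j,\qquad\E z^J(-1)^{j+J}=b^j .
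\]
A regular unprimed step contributes a factor $1$ at phase $0$, and a mean factor $(z+\zeta)/2$ at phase $1$. An exceptional one contributes $2$ and $0$, respectively. Finally, $B'$ has law $\beta$ for a regular step and is $0$ for an exceptional one. Put
\[
A_+=\frac{2+z+\zeta}4,\quad A_-=\frac{2-z-\zeta}4,\quad
A'_+=\frac{3+(2-z)\bar\zeta}4,\quad A'_-=\frac{3-(2+z)\bar\zeta}4 .
\]
For $y\ge1$ we obtain
\[
g_{rr}=A_+A'_+a^y+A_-A'_-b^y,\qquad g_{re}=A_+a^y+A_-b^y,\qquad
g_{er}=A'_+a^y+A'_-b^y,\qquad g_{ee}=a^y+b^y .
\]
At $y=0$ the values are $1,1,1,2$. Negative $y$ is obtained by exchanging the two floors and conjugating. Direct expansion gives
\[
A_+A'_+=1-\frac{c_s}2+\frac{zc_u}8,\qquad A_-A'_-=\frac{c_s}2-\frac{zc_u}8,\qquad
A'_\pm-\bar A_\pm=\pm\frac{(1\mp z)(\bar\zeta-\bar z)}4 .
\]

Write $\hat g(T)=\sum_yg(y)e^{-iTy}$. The coefficient of $c_u/8$ in $g_{rr}$ vanishes at $y=0$, and for $y\ge1$ it equals $a^y+b^y+(z-1)a^y-(1+z)b^y$. By \eqref{eq:half}, its transform is at most $|P_a-1|+\sqrt{2P_a}+|P_b-1|+\sqrt{2P_b}$ in modulus. The Cauchy--Schwarz inequality gives $|P-1|+\sqrt{2P}\le\sqrt{3/2}\,(P+1)$. Hence
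\[
|\hat g_{rr}|\le(1-\tfrac{c_s}2)P_a+\tfrac{c_s}2P_b+0.154\,c_u(P_a+P_b+2).
\]
Next, $g_{er}(y)=\bar A_+a^{(y)}+\bar A_-b^{(y)}$ for $y\le0$. Also $|\zeta-z|=\sqrt{2c_u}$ and $4|A_-|\le2\sqrt{2c_s}+\sqrt{2c_u}$. So, by \eqref{eq:half},
\[
|\hat g_{re}|=|\hat g_{er}|\le P_a+\tfrac12\big(\sqrt{2c_s}+\sqrt{c_u/2}\big)P_b+\tfrac14\big(\sqrt{c_uP_a}+\sqrt{c_uP_b}\big).
\]
Finally, $\hat g_{ee}=P_a+P_b$.

Averaging over $K_x$ and $K'_x$ gives $\mathcal Te_{t,s}=\int M(T)\,e_{T,s+T}$, where
\begin{equation}\label{eq:M}
|M|\le\gamma^2|\hat g_{rr}|+2\eps\gamma|\hat g_{er}|+\eps^2\hat g_{ee},\qquad
\gamma=\Big|\sum_k\nu(k)e^{ik(s+T)}\Big| .
\end{equation}

To bound $\gamma$, let $\theta\in[-\pi,\pi]$ represent $s+T$. Put $c=c_\theta$, $p=e^{-\rho c}\ge729\eps$ and $\Theta=6\theta-\rho\sin\theta$. Then $\Theta^2\le36\theta^2\le178c$. So the modulus of $e^{\rho(e^{i\theta}-1)}-\eps e^{6i\theta}$ is at most
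\[
\sqrt{(p-\eps)^2+\eps p\,\Theta^2}\le p-\eps+90\eps c .
\]
Since $|3+e^{i\theta}|^2=16(1-3c/8)$, equation \eqref{eq:nu} gives
\[
(\gamma+\eps)^2\le\frac{(e^{-3c/4}+0.0063c)^2}{1-3c/8}\le\varphi(c):=\frac{e^{-1.44c}}{1-3c/8}.
\]
On $[0,2]$ we have
\begin{equation}\label{eq:phi}
\varphi(c)\ge\tfrac15,\qquad(1+0.05c)(1+0.7c)\,\varphi(c)\le e^{-c/4}.
\end{equation}
The first inequality holds because the maximum of $1/\varphi$ is $4.45\ldots$. For the second, the function $c^{-1}\log\frac{1+0.7c}{1-3c/8}$ is convex, since the derivative of the logarithm is convex. It is below $1.14$ at both endpoints.

In \eqref{eq:M} we now use the inequalities
\[
\eps\gamma\sqrt{2c_s}\le0.025\gamma^2c_s+20\eps^2,\qquad
\eps\gamma\sqrt{c_u/2}\le0.01\gamma^2c_u+12.5\eps^2,
\]
\[
\tfrac12\eps\gamma\sqrt{c_uP}\le0.01\gamma^2c_uP+6.25\eps^2,\qquad
\gamma^2(1-\tfrac{c_s}2)+2\eps\gamma+\eps^2\le(\gamma+\eps)^2(1-\tfrac{c_s}2)+\eps c_s .
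\]
They yield
\begin{equation}\label{eq:major}
|M|\le\varphi(c_{s+T})\,(1+0.05c_s+0.7c_u)\,\Pi+\eps^2(34P_b+13),
\end{equation}
where $\Pi$ is the probability density proportional to
\[
(1-\tfrac{c_s}2)P_a+\tfrac{c_s}2P_b+0.025\,c_s(P_a+P_b)+0.175\,c_u(P_a+P_b+2).
\]
Put $\kappa=c_u+c_s$. Then $\Pi=(1-\pi_0)P_a+\pi_0\Pi_0$, where $\pi_0\le0.53\kappa$ and $\Pi_0$ is a mixture of $P_b$ and the uniform density.

\subsection{A Lyapunov Function}

The map $z\mapsto q=1/(1-z)$ sends the closed unit disc, without the point $1$, to the half-plane $\Re q\ge1/2$. It sends $a$ to $q+1$. On this half-plane define
\[
R(q,u)=\frac1{1-\frac i3q^{1/3}\sin u},\qquad F(q,u)=750R+q^{2/3}(5+R),
\]
and on the unit circle put $V(t,s)=22000+\Re F(q,u)$. Let $x=|q|^{-1/3}\le1.26$. Since $|\arg q^{1/3}|\le\pi/6$,
\begin{equation}\label{eq:R}
|R|\le\frac2{\sqrt3},\qquad|R-1|\le\frac2{\sqrt3}\min\Big(1,\frac{|\sin u|}{3x}\Big).
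\end{equation}
Together with $\Re q^{2/3}\ge\frac12x^{-2}$, this gives
\begin{equation}\label{eq:Vlow}
V\ge21100+1.3x^{-2}.
\end{equation}

As a function of $z$, $F$ is analytic and $O(|1-z|^{-2/3})$, so it is the Poisson integral of its boundary values. At the point $(T,s+T)$ the variable $u$ takes the value $s$. Therefore
\[
\int V(T,s+T)P_a=22000+\Re F(q+1,s).
\]
The points $b$ and $0$ are sent into $|q|\le1$, so
\begin{equation}\label{eq:Vup}
\int V(T,s+T)P_b\le22900,\qquad\int V(T,s+T)\le22900 .
\end{equation}

\begin{Lem}\label{lem:lyap}
For $z\ne\pm1$ we have $e^{-\kappa/8}\int V(T,s+T)\,\Pi\le V(t,s)-0.06$.
\end{Lem}

\begin{proof}
We first change $q$ to $q+1$. We have $\partial_qR=R(R-1)/(3q)$, and $|q|$ increases along the segment from $q$ to $q+1$. By \eqref{eq:R} and $|\sin s|\le\sqrt{2\kappa}$,
\[
|F(q+1,s)-F(q,s)|\le750\cdot\tfrac4{27}x^2\sqrt{2\kappa}+4.6x\le200x\sqrt\kappa+4.6x .
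\]

Next we change $u$ to $s$. Write $R=R(q,u)$ and $R'=R(q,s)$. Then
\[
R'-R=\tfrac i3q^{1/3}(\sin s-\sin u)RR' .
\]
By \eqref{eq:R}, $|RR'-1|\le\frac89\sqrt\kappa/x$. Also $|\sin s-\sin u|\le|1-z|=x^3$, and
\[
|\sin s-\sin u-\sin t|=4\big|\sin\tfrac u2\sin\tfrac t2\sin\tfrac s2\big|\le x^3\kappa/2 .
\]
So $R'-R$ differs from $\frac i3q^{1/3}\sin t$ by at most $\frac8{27}x\sqrt\kappa+\frac16x^2\kappa$.

For the main term, note that $q=\frac12+\frac i2\cot\frac t2$ and $x^3\le2\sqrt\kappa$. Hence
\[
\sin t\,\Im q=\cos^2\tfrac t2=1-x^6/4\ge1-\kappa .
\]
Moreover $\Im q^{1/3}$ has the sign of $\Im q$, and its modulus is at least $x^2|\Im q|/3$. Thus
\[
\Re\big[(750+q^{2/3})\tfrac i3q^{1/3}\sin t\big]\le-\tfrac13(1+250x^2)(1-\kappa).
\]

Collecting terms, and using $x\le1.26$,
\[
\Re F(q+1,s)-\Re F(q,u)\le-\tfrac13-83x^2+4.6x+423x\sqrt\kappa+0.3\sqrt\kappa/x+332\kappa .
\]
We now apply
\[
4.6x\le0.12+44.1x^2,\qquad423x\sqrt\kappa\le38x^2+1178\kappa,\qquad0.3\sqrt\kappa/x\le0.15+0.15\kappa x^{-2}.
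\]
The difference above is then at most $-0.06+\kappa(1510+0.15x^{-2})$.

By \eqref{eq:Vlow} and \eqref{eq:Vup}, the integral of $V$ against $\Pi_0$ exceeds $V(t,s)$ by at most $1800$. Since $\pi_0\le0.53\kappa$,
\[
\int V(T,s+T)\,\Pi\le V-0.06+\kappa(2465+0.15x^{-2})\le(1+\kappa/8)(V-0.06).
\]
The last step uses \eqref{eq:Vlow}. This proves the lemma.
\end{proof}

\subsection{Conclusion}

Let $\mathcal Kf(t,s)=\int|M(T)|f(T,s+T)$, so that $\|\mathcal T^je_{t,s}\|_\infty\le\mathcal K^j1(t,s)$. Put
\[
\alpha(c)=(1+0.7c)e^{c/8},\qquad\Omega(t,s)=\alpha(c_u)/\varphi(c_s)\in[1,16].
\]
By \eqref{eq:phi}, we have $(1+0.05c_s+0.7c_u)\,\alpha(c_s)\le e^{-\kappa/8}\Omega$ and $\alpha(c_s)\le\Omega$. Also $\Omega(T,s+T)=\alpha(c_s)/\varphi(c_{s+T})$ and $1/\varphi\le5$. Combining \eqref{eq:major}, \eqref{eq:Vup} and Lemma~\ref{lem:lyap}, we get
\[
\mathcal K(\Omega V)\le\Omega\,\big(V-0.06+5\cdot47\cdot22900\,\eps^2\big)\le\Omega V-0.03 .
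\]
Iterating gives $\sum_{j\ge0}\mathcal K^j1\le16V/0.03$ whenever $z\ne\pm1$.

At $t=s=0$ we have $g_{rr}=g_{re}=g_{er}=1$ and $g_{ee}(y)=1+(-1/3)^{|y|}$. So $\mathcal T1=1+\eps^2\int P_{-1/3}\,e_{T,T}$. Telescoping and using \eqref{eq:Vup} with $b=-1/3$, we conclude that
\[
\E\overline W^2\le1+\eps^2\int P_{-1/3}\sum_{j\ge0}\mathcal K^j1(T,T)\le1+\frac{16\cdot22900\,\eps^2}{0.03}<2 .
\]
\hfill$\square$

\end{document}
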